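\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Part}{\mathrm{Part}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title{Matrix partitions, MMSNP and complete instances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the matrix partition problems of Feder, Hell, Klein and
Motwani up to quasi-polynomial time. For every matrix $M$ the
$M$-partition problem is NP-complete or solvable in time
$n^{O(\log n)}$, and a finite algebraic test tells which. Such a theorem
was known when arbitrary lists are part of the input. Ours needs no
lists, and it holds for relational structures of every arity. It follows
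from an equivalence between MMSNP and colouring problems in which every
small set of vertices has to carry a constraint. As a consequence, the
dichotomy for MMSNP extends, up to quasi-polynomial time, to the monadic
SNP sentences in which no symbol that occurs negated lies on a cycle of a
clause.
\end{abstract}

\maketitle

\section{Introduction}

Many classical graph decompositions put conditions on edges and on
non-edges at the same time: split partitions, clique cutsets, homogeneous
sets and skew partitions are examples. Feder, Hell, Klein and Motwani
\cite{FHKM} gave them a common form. Let $M$ be a symmetric matrix over
$\{0,1,*\}$, indexed by a finite set $D$. An {\it $M$-partition} of a
graph is a map $\varphi$ from its vertices to $D$ such that distinct
vertices $u,v$ are adjacent if $M_{\varphi(u)\varphi(v)}=1$ and
non-adjacent if $M_{\varphi(u)\varphi(v)}=0$. Matrices without a $1$ give
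the graph homomorphism problems. Their analogues for digraphs are already
as general as Constraint Satisfaction Problems (CSP) \cite{FV}.

The complexity of finding an $M$-partition has mostly been studied one
small matrix at a time \cite{FKKR,CEHS,CPPW,FHT}, see the survey of Hell
\cite{Hell}. The main general result is due to Feder and Hell \cite{FH}:
if every vertex comes with an arbitrary list of allowed parts, then the
problem is NP-complete or quasi-polynomial. The problem without lists has
remained unclassified, even after Bulatov \cite{Bul} and Zhuk \cite{Zh}
proved the CSP dichotomy. Barsukov and Kant\'e \cite{BK} raised the
dichotomy question for general relational structures, and Barsukov and
Guzm\'an-Pro \cite{BG} recently classified the sandwich version for
graphs. Our main result is the following.

\begin{theorem}\label{matrix}
For every matrix $M$ the $M$-partition problem is NP-complete or solvable
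in time $n^{O(\log n)}$. The same holds for matrix partitions of
digraphs, hypergraphs and relational structures of any finite type,
without lists or with lists from any fixed family. There is an algorithm
that, given the matrix, returns an alternative that holds.
\end{theorem}

The two alternatives exclude each other unless NP has quasi-polynomial
algorithms. Under this assumption we determine exactly which matrix
partition problems are NP-complete; the criterion is
Theorem~\ref{criterion}. We do not prove that the remaining problems are
polynomial. As far as we know this is open even with lists.

The question belongs to the programme of Feder and Vardi \cite{FV}. They
isolated the class Monotone Monadic Strict NP (MMSNP) and reduced it to
CSP and back. Kun \cite{Kun} made the equivalence deterministic by an
efficient construction for the Sparse Incomparability Lemma. Monotonicity
is essential here: without it one gets all of NP up to polynomial
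equivalence \cite{FV}, see also \cite{KN}. Matrix partitions are the
basic non-monotone colouring problems, since deleting an edge creates a
new constraint.

We work with a class of problems $\Part(\Theta)$ that contains both MMSNP
and all matrix partition problems. In an instance, every set of at most
$r$ vertices carries exactly one constraint from a fixed family, and
there may be an MMSNP condition in addition. The definition is in
Section~2. Theorem~\ref{matrix} comes from the following equivalence.

\begin{theorem}\label{equiv}
Let $\Theta$ be a template that has an unsatisfiable instance. There are
finitely many MMSNP languages $L_1,\dots,L_m$ with the following
properties.
\begin{enumerate}
\item Every $L_i$ has a polynomial time reduction to $\Part(\Theta)$.
\item From an instance with $n$ vertices, $n$ larger than a constant, one
can compute in time $n^{O(\log n)}$ a list of pairs $(i,{\bf J})$, where
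${\bf J}$ has at most $n$ elements, such that the instance is satisfiable
iff ${\bf J}\in L_i$ for some pair on the list.
\end{enumerate}
\end{theorem}

We give two more applications. A sentence of {\it monadic SNP} (without
equality) asks for unary predicates such that none of finitely many
conjunctions of literals is realized. It is in MMSNP if no input symbol
is negated in these conjunctions. The {\it incidence graph} of a
conjunction joins each literal of an input symbol to the variables that
occur in it. The next theorem says that monotonicity is needed only for
symbols on cycles.

\begin{theorem}\label{logic}
Let $\Phi$ be a sentence of monadic SNP, and let $\tau$ be the set of
input symbols that are negated in some conjunction of $\Phi$. Suppose
that no literal with a symbol from $\tau$ lies on a cycle of the
incidence graph of its conjunction. Then the problem defined by $\Phi$ is
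NP-complete or solvable in time $n^{O(\log n)}$.
\end{theorem}

Kun's theorem restricts a CSP to sparse inputs. The second application
concerns restrictions to dense ones.

\begin{theorem}\label{dense}
Let ${\bf T}$ be a finite relational structure. Let $\mathcal{C}$ be a
class of structures of the same type that is defined by finitely many
forbidden induced substructures and is closed under adding tuples. Then
$\CSP({\bf T})\cap\mathcal{C}$ is NP-complete or solvable in time
$n^{O(\log n)}$.
\end{theorem}

Here is the idea of the proof. The algorithm of Feder and Hell covers all
solutions by quasi-polynomially many list assignments, on each of which
the problem becomes a CSP. If lists are part of the input, one hard CSP
among these makes the whole problem hard. Without lists this is false:
a single $*$ on the diagonal of $M$ makes the problem trivial, whatever
its list version is. We therefore do not impose the lists. We use them
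only to divide the vertices into sorts. For every tuple of sorts we
choose a constraint that the lists satisfy automatically, and we impose
it on {\it all} tuples of vertices of these sorts. We call such a choice
a {\it frame}. The resulting problem is monotone, so it is in MMSNP.
Unlike the list problem, it can always be simulated by the original one.

The tools have well-known ancestors. The simulation replaces each vertex
by a fibre and reads off the most frequent colour, as in the Sparse
Incomparability Lemma \cite{FV,Kun}. A pseudorandom blow-up was used for
matrix partitions in \cite{BK}. The covering by lists goes back to
Yannakakis \cite{Y} and to \cite{FHKM,FH}, and our version of it for
higher arity follows the hypergraph container method \cite{BMS,ST}.
Quasi-polynomial algorithms for several CSPs on complete instances were
given by Anand, Lee and Sharma \cite{ALS}.

Section~2 fixes the terminology. Section~3 introduces frames and the
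blow-up. In Section~4 we construct the list assignments. The four
theorems above are proved in Section~5.

\section{Definitions, notations}

All structures are finite, and all relational symbols have positive
arity. For a finite set $\T$ of structures of one type, $\CSP(\T)$ is the
class of structures that have a homomorphism to a member of $\T$. A {\it
Siggers polymorphism} of ${\bf T}$ is a homomorphism
$f:{\bf T}^4\to{\bf T}$ with $f(x,y,z,x)=f(y,x,y,z)$ for all $x,y,z$.

Let $\sigma$ be a finite type and $D$ a finite set of colours. A {\it
pattern} is a nonempty $\sigma$-structure, not necessarily connected,
with a colouring of its elements. A colouring of a $\sigma$-structure
{\it avoids} a set $\F$ of patterns if no member of $\F$ has a
colour-preserving homomorphism into it. The MMSNP languages are the
classes of structures that have a colouring avoiding a fixed finite $\F$.
We use two known theorems.

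\begin{theorem}[Feder and Vardi \cite{FV}, Kun \cite{Kun}]\label{FVK}
Every MMSNP language is polynomial time equivalent to $\CSP(\T)$ for some
finite set $\T$ of structures.
\end{theorem}

\begin{theorem}[Bulatov \cite{Bul}, Zhuk \cite{Zh}]\label{BZ}
$\CSP({\bf T})$ is in P if ${\bf T}$ has a Siggers polymorphism, and it
is NP-complete otherwise.
\end{theorem}

Call ${\bf T}\in\T$ {\it maximal} if ${\bf T}\to{\bf T}'$ implies
${\bf T}'\to{\bf T}$ for every ${\bf T}'\in\T$. The next lemma is
standard.

\begin{lemma}\label{union}
$\CSP(\T)$ is in P if every maximal member of $\T$ has a Siggers
polymorphism, and it is NP-complete otherwise. In particular, every MMSNP
language is in P or NP-complete.
\end{lemma}

\begin{proof}
Every member of $\T$ maps to a maximal one, so the others may be dropped.
If ${\bf T}$ is maximal, then ${\bf J}\to{\bf T}$ iff the disjoint union
of ${\bf J}$ and ${\bf T}$ is in $\CSP(\T)$. Now apply
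Theorems~\ref{BZ} and~\ref{FVK}.
\end{proof}

\begin{definition}
A {\it template} $\Theta$ consists of a finite nonempty set $D$ of
colours, an integer $r\ge2$, sets $\Gamma_1,\dots,\Gamma_r$, a finite
type $\sigma$ and a finite set $\F$ of $D$-coloured $\sigma$-patterns.
Each $\Gamma_j$ is a nonempty set of subsets of $D^j$ that is closed
under permuting the coordinates.

An {\it instance} $G$ consists of a finite set $V$ of vertices, a
$\sigma$-structure on $V$, and a relation $G(v_1,\dots,v_j)\in\Gamma_j$
for every tuple of $j$ distinct vertices, $1\le j\le r$. Permuting the
tuple permutes the coordinates of the relation accordingly. Thus every
nonempty set of at most $r$ vertices carries exactly one {\it
constraint}.

A {\it solution} is a colouring $\varphi:V\to D$ that avoids $\F$ and
satisfies $(\varphi(v_1),\dots,\varphi(v_j))\in G(v_1,\dots,v_j)$ for all
these tuples. The set of satisfiable instances is denoted by
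$\Part(\Theta)$.
\end{definition}

Clearly $\Part(\Theta)$ is in NP. The point of the definition is that
$\Gamma_j$ need not contain $D^j$, so a constraint cannot be left out. If
$\Gamma_j=\{D^j\}$ for every $j$, we get MMSNP. We say that $\Theta$ is
{\it plain} if $\sigma$ and $\F$ are empty.

The $M$-partition problem for graphs is given by the plain template with
$r=2$, $\Gamma_1=\{D\}$ and $\Gamma_2=\{E_0,E_1\}$, where
$$E_i=\{(a,b): M_{ab}\in\{i,*\}\}.$$
To allow lists, put them in $\Gamma_1$.

For a general type $\tau$ one is given an array
$M_R:D^k\to\{0,1,*\}$ for every $k$-ary $R\in\tau$. A tuple whose colours
have entry $1$ must be in $R$, and a tuple whose colours have entry $0$
must not. Tuples with repeated elements may be included in this rule or
exempted from it. Let $r\ge2$ bound the arities, and assign every tuple
to the set of its elements. The presence or absence of the tuples
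assigned to a $j$-element set, together with the list if $j=1$,
determines which colourings of this set are allowed. Let $\Gamma_j$
consist of all the relations that arise in this way. Every input gives an
instance with the same solutions. Conversely, every instance comes from
an input that is easy to compute, because the tuples assigned to
different sets can be chosen independently. The same applies to
hypergraphs. So every matrix partition problem is polynomial time
equivalent to $\Part(\Theta)$ for a plain template $\Theta$.

\section{Frames and the blow-up}

Fix a template $\Theta$. The set of {\it sorts} is
$S=\Gamma_1\times 2^D$. For a sort $s=(U,L)$ put $U_s=U$. In this section
the second coordinate is only a name: it does not restrict the colours.

\begin{definition}
A {\it frame} $B$ chooses a relation $B(s_1,\dots,s_j)\in\Gamma_j$ for
every $2\le j\le r$ and all $s_1,\dots,s_j\in S$.

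A {\it sorted instance} $J$ consists of a finite set $W$, a sort $s(w)$
for every $w\in W$, a $\sigma$-structure on $W$, and an arbitrary set of
pairs $(\bar w,R)$ with $\bar w\in W^j$, $R\in\Gamma_j$ and $2\le j\le r$.
The entries of $\bar w$ need not be distinct.

The relation $R$ is {\it required} on $\bar w=(w_1,\dots,w_j)$ if
$(\bar w,R)$ is listed in $J$, or $R=B(s(w_1),\dots,s(w_j))$, or
$(\bar w,R)$ arises from a pair of one of these two kinds by permuting
the coordinates. A {\it $B$-solution} of $J$ is a colouring
$\psi:W\to D$ that avoids $\F$, has $\psi(w)\in U_{s(w)}$ for every $w$,
and satisfies every required relation.
\end{definition}

There are finitely many frames. We regard a sorted instance as a
structure whose type consists of $\sigma$, a unary symbol for each sort
and a symbol for each relation in $\Gamma_2,\dots,\Gamma_r$. Let $L_B$ be
the class of structures of this type in which no element has two sorts,
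and the elements that have a sort induce a sorted instance with a
$B$-solution.

\begin{lemma}\label{monotone}
$L_B$ is an MMSNP language.
\end{lemma}

\begin{proof}
Forbid the following patterns:
\begin{enumerate}
\item an element with two different sorts and any colour;
\item an element of sort $s$ whose colour is not in $U_s$;
\item a member of $\F$, with a sort given to each of its elements;
\item $j$ elements with any sorts that form a tuple of the symbol
$R\in\Gamma_j$, coloured by a tuple outside $R$;
\item $j$ elements with sorts $s_1,\dots,s_j$ and no other tuples,
coloured by a tuple outside $B(s_1,\dots,s_j)$.
\end{enumerate}
Every element of these patterns has a sort, so elements without a sort
play no role. Homomorphisms need not be injective, so (4) and (5) also
cover tuples with repeated entries.
\end{proof}

A sorted instance may require several relations on the same tuple, while
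an instance of $\Theta$ has room for only one. We will spread them over
the fibres of a blow-up, guided by a pseudorandom instance of constant
size. It plays the part that expander relations play in \cite{Kun}.

\begin{lemma}\label{random}
There is an instance $H$ on a set $[N]=\{1,\dots,N\}$, $N\ge1$, with the
following property. Whenever $2\le j\le r$, $R\in\Gamma_j$, and
$A_1,\dots,A_j\subseteq[N]$ have at least $N/|D|$ elements each, there
are distinct $n_1,\dots,n_j$ with $n_i\in A_i$ and $H(n_1,\dots,n_j)=R$.
\end{lemma}

\begin{proof}
Choose the constraint on every set uniformly and independently. Since
$\Gamma_j$ is closed under permutations, the relation is uniform in every
enumeration of the set. Put $\gamma=\max_j|\Gamma_j|$ and
$m=\lfloor N/(r|D|)\rfloor$. Given $A_1,\dots,A_j$, choose pairwise
disjoint $m$-element subsets of them. These have $m^j\ge m^2$
transversals, which are different sets. So the probability that none of
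them gets $R$ is at most $e^{-m^2/\gamma}$. There are at most
$r\gamma2^{rN}$ choices of $j$, $R$ and the sets $A_i$, and
$r\gamma2^{rN}e^{-m^2/\gamma}<1$ for large $N$.
\end{proof}

\begin{theorem}[Algorithm]\label{blowup}
Let $B$ be a frame. From a sorted instance $J$ on $W$ one can construct
in polynomial time an instance $G$ of $\Theta$ on $W\times[N]$ that is
satisfiable iff $J$ has a $B$-solution.
\end{theorem}

\begin{proof}
A tuple belongs to a $\sigma$-relation of $G$ iff its projection to $W$
belongs to the same relation of $J$. The unary constraint on $(w,n)$ is
$U_{s(w)}$.

Consider distinct vertices $(w_1,n_1),\dots,(w_j,n_j)$, where
$2\le j\le r$. If $n_1,\dots,n_j$ are distinct and $H(n_1,\dots,n_j)$ is
required on $(w_1,\dots,w_j)$, let $H(n_1,\dots,n_j)$ be their
constraint. This rule does not depend on the enumeration of the set.
Enumerate every remaining set in some way and give it the constraint
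$B(s(w_1),\dots,s(w_j))$. In both cases the constraint is required on the
projection of the tuple.

If $\psi$ is a $B$-solution, then $\varphi(w,n)=\psi(w)$ satisfies all
constraints of $G$. It avoids $\F$ because the projection is a
colour-preserving homomorphism of $\sigma$-structures.

Conversely, let $\varphi$ be a solution of $G$. Let $\psi(w)$ be a most
frequent colour on $\{w\}\times[N]$, and put
$$A_w=\{n:\varphi(w,n)=\psi(w)\}.$$
Then $|A_w|\ge N/|D|$ and $\psi(w)\in U_{s(w)}$. Suppose that $R$ is
required on $(w_1,\dots,w_j)$. Lemma~\ref{random} gives distinct
$n_i\in A_{w_i}$ with $H(n_1,\dots,n_j)=R$. The vertices $(w_i,n_i)$ are
distinct even if the $w_i$ are not, and their constraint is $R$. Hence
$(\psi(w_1),\dots,\psi(w_j))\in R$.

Finally, pick $n(w)\in A_w$ for every $w$. The map $w\mapsto(w,n(w))$ is
a colour-preserving homomorphism of $\sigma$-structures, so $\psi$ avoids
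$\F$.
\end{proof}

\section{Construction of free boxes}

A {\it box} on $V$ assigns a nonempty list $\lambda(v)\subseteq D$ to
every vertex. It {\it contains} the colouring $\varphi$ if
$\varphi(v)\in\lambda(v)$ for all $v$. A box is {\it free} if, whenever
$2\le j\le r$ and $L_1,\dots,L_j$ are lists occurring in it, not
necessarily distinct, some relation in $\Gamma_j$ contains
$L_1\times\dots\times L_j$. A colouring is {\it thick} if every colour
that it uses is used at least $r$ times.

\begin{theorem}[Algorithm]\label{boxes}
Given an instance $G$ with $n\ge2$ vertices, one can construct in time
$n^{O(\log n)}$ a set of free boxes such that every thick solution of $G$
is contained in one of them. If $r=2$ and the relations in $\Gamma_2$
cover $D^2$, then the same holds for all solutions.
\end{theorem}

\begin{proof}
We describe a nondeterministic polynomial time procedure that guesses
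$O(\log^2n)$ bits and either stops without output or outputs a free box.
For every thick solution $\varphi$, the correct guesses will lead to a
box that contains $\varphi$. It then suffices to try all guesses.

First guess the set $D_0$ of colours used by $\varphi$, and $r$ distinct
{\it representatives} of each of these colours. Start with
$\lambda(v)=D_0$ for all $v$. As long as the box is not free we perform a
{\it phase}. A phase picks one list $L$ with $|L|\ge2$ that occurs in the
box, and deletes one colour from the list of {\it every} vertex whose
list is $L$. It changes no other list.

The number of phases is bounded by a constant. Indeed, number the subsets
of $D$ by distinct integers $0\le\nu(L)<2^{|D|}$ so that proper subsets
get smaller numbers. A phase decreases the sum of $2^{\nu(L)}$ over the
distinct lists that occur. So there are at most $2^{2^{|D|}}$ phases.

\smallskip

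{\bf A phase.} Let $L_1,\dots,L_j$ be lists of the box whose product is
contained in no relation of $\Gamma_j$. After permuting them we may
assume that $L_i=\{a_i\}$ for $i\le p$ and $|L_i|\ge2$ for $i>p$, where
$p\ge0$. Choose distinct representatives $u_1,\dots,u_p$ of the colours
$a_1,\dots,a_p$. If the guesses are correct, then $p<j$, since otherwise
$G(u_1,\dots,u_j)$ would contain the product. We stop without output if
$p=j$.

For $p<i\le j$ let $W_i$ start as the set of vertices with list $L_i$.
These sets are maintained separately, even if some of the lists coincide.
We will remove vertices from them in {\it rounds}. When $v$ is removed
from $W_i$, we record for the pair $(i,v)$ a colour of $L_i$ that is
different from $\varphi(v)$.

As soon as $|W_i|\le r^2$ for some $i$, we guess $\varphi$ on $W_i$ and
record such a colour for the remaining vertices of $W_i$, too. This is
possible as $|L_i|\ge2$. Then we delete the colours recorded for this
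index $i$ from the lists, discard all other records, and end the phase.

\smallskip

{\bf A round.} Suppose that $|W_i|>r^2$ for all $i>p$. Consider sequences
$$x=\big((u_1,a_1),\dots,(u_q,a_q)\big),\qquad p\le q\le j,$$
of vertex-colour pairs that begin with the $p$ pairs fixed above. Call
$(v_{q+1},\dots,v_j)\in W_{q+1}\times\dots\times W_j$ {\it bad} for $x$
if the vertices $u_1,\dots,u_q,v_{q+1},\dots,v_j$ are distinct and
$$\{a_1\}\times\dots\times\{a_q\}\times L_{q+1}\times\dots\times L_j
\not\subseteq G(u_1,\dots,u_q,v_{q+1},\dots,v_j).$$
Let $\rho(x)$ be the proportion of bad tuples in
$W_{q+1}\times\dots\times W_j$. For $q=j$ this product consists of the
empty tuple. Put $\delta_q=(2|D|)^{-q-1}$. Call $x$ {\it true} if
$a_i=\varphi(u_i)$ for all $i\le q$.

For the sequence of length $p$, a tuple is bad whenever the $j$ vertices
are distinct. For a random tuple this fails with probability at most
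$\binom r2/r^2<1/2$. So this true sequence has $\rho>1/2\ge\delta_p$. On
the other hand, every true sequence of length $j$ has $\rho=0$, because
$\varphi$ is a solution. Hence a longest true sequence $x$ with
$\rho(x)\ge\delta_q$, where $q$ is its length, has $q<j$. We guess such
an $x$, using $O(\log n)$ bits. We stop without output unless the guessed
sequence has $q<j$ and $\rho(x)\ge\delta_q$.

Now remove from $W_{q+1}$ every vertex $v$ for which there is an
$a\in L_{q+1}$ with
$$\rho\big(x,(v,a)\big)\ge\delta_{q+1},$$
and record such an $a$ for $(q+1,v)$. If $x$ was guessed correctly, then
$a\ne\varphi(v)$ by the maximality of its length.

Let $\mu$ be the proportion of $W_{q+1}$ that is removed. If
$(v,v_{q+2},\dots,v_j)$ is bad for $x$, then $(v_{q+2},\dots,v_j)$ is bad
for $(x,(v,a))$ for some $a\in L_{q+1}$. So, for a vertex $v$ that is not
removed, the proportion of bad tuples among those starting with $v$ is
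less than $|D|\delta_{q+1}=\delta_q/2$. Therefore
$$\delta_q\le\rho(x)\le\mu+\delta_q/2,$$
and $\mu\ge\delta_r/2$. This holds whether or not $x$ is true. Thus every
round removes a constant proportion of one of at most $r$ sets, and a
phase has $O(\log n)$ rounds. Altogether we guess $O(\log^2n)$ bits, and
with correct guesses the colour $\varphi(v)$ is never deleted from
$\lambda(v)$.

\smallskip

Thickness was used only to find $u_1,\dots,u_p$. If $r=2$ and $\Gamma_2$
covers $D^2$, then $p\le1$ in every phase, and one representative of each
used colour is enough.
\end{proof}

\begin{remark}
The number of boxes cannot be made polynomial. Take the $3\times3$ matrix
with diagonal $(1,0,*)$ and $*$ elsewhere. The solutions are the pairs of
a clique and an independent set that are disjoint, and no list of a free
box contains both of the first two colours. So free boxes that contain
all solutions give cuts that separate all such pairs. Some graphs need
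superpolynomially many cuts for this \cite{Goos}, and even
$2^{\tilde\Omega(\log^2n)}$ of them \cite{BBGJK}. A polynomial version of
Theorem~\ref{matrix} therefore needs an algorithm that does not cover all
solutions by free boxes.
\end{remark}

\section{Matrix partitions vs MMSNP}

Theorem~\ref{boxes} misses the solutions that use some colour fewer than
$r$ times. There are at most $(r-1)|D|$ vertices with such colours, and we
will absorb them into the template.

Let $\mathcal{Z}$ be the finite set of instances $Z$ whose vertex set is
$X=[k]$ for some $0\le k\le(r-1)|D|$, and whose constraints are satisfied
by at least one colouring. An instance {\it extends} $Z$ if it induces
$Z$ on $X$ and has at least one more vertex.

\begin{lemma}\label{rare}
For every $Z\in\mathcal{Z}$ there is a template $\Theta^Z$ with the same
$r$, and a polynomial time map that assigns to every instance $G$ of
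$\Theta$ on $V$ extending $Z$ an instance $G^Z$ of $\Theta^Z$ on
$V\setminus X$, such that the following hold.
\begin{enumerate}
\item The solutions of $G^Z$ are exactly the colourings
$v\mapsto(\varphi|_X,\varphi(v))$, where $\varphi$ is a solution of $G$.
\item Every nonempty instance of $\Theta^Z$ equals $G^Z$ for some $G$
that can be found in polynomial time.
\end{enumerate}
If $\Theta$ is plain, then so is $\Theta^Z$.
\end{lemma}

\begin{proof}
The new colours are the pairs $(\xi,a)$, where $\xi:X\to D$ satisfies the
constraints of $Z$ and $a\in D$.

Let $1\le j\le r$. Take any family of relations $R_Y\in\Gamma_{j+|Y|}$,
indexed by the sets $Y\subseteq X$ with $j+|Y|\le r$, where each $Y$ is
listed in increasing order. The family defines the relation
$$\big\{\big((\xi,a_1),\dots,(\xi,a_j)\big):
(a_1,\dots,a_j,\xi|_Y)\in R_Y\text{ for all }Y\big\}.$$
Let $\Gamma^Z_j$ be the set of these relations. It is nonempty and closed
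under permutations. The constraint $G^Z(v_1,\dots,v_j)$ is the one
defined by $R_Y=G(v_1,\dots,v_j,Y)$. The binary constraints force a
common $\xi$ on all vertices. So the colourings that satisfy the
constraints of $G$ and those of $G^Z$ correspond as in (1).

The new type $\sigma^Z$ has a symbol for each symbol of $\sigma$ and each
way of filling some of its positions, possibly none but not all, with
elements of $X$. Thus a $\sigma^Z$-structure on a set $V'$ encodes a
$\sigma$-structure on $V'\cup X$ that agrees with $Z$ on $X$, and this
defines the $\sigma^Z$-structure of $G^Z$. A homomorphism of
$\sigma^Z$-structures extends by the identity on $X$ to a homomorphism of
the encoded structures. A colouring with a common $\xi$ encodes a
colouring of $V'\cup X$.

Let $f\ge1$ bound the size of the members of $\F$. The new patterns are
the nonempty coloured $\sigma^Z$-structures with at most $f$ elements and
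a common $\xi$ for which the encoded colouring does not avoid $\F$. If a
new pattern maps into $G^Z$, then a member of $\F$ maps into $G$, by
composition. If a member of $\F$ maps into $G$, then the part of its
image outside $X$ induces a new pattern in $G^Z$; if this part is empty,
take any single vertex instead. This proves (1).

For (2), choose a defining family for each constraint. Every set that is
not contained in $X$ is the union of a unique nonempty set outside $X$
and a unique $Y\subseteq X$, so it gets exactly one constraint. Decode
the $\sigma^Z$-structure as above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equiv}]
Take the languages $L_B$, where $Z$ ranges over $\mathcal{Z}$ and $B$
over the frames of $\Theta^Z$. They are in MMSNP by
Lemma~\ref{monotone}.

(1) Consider an input of $L_B$. If some element has two sorts, output a
fixed unsatisfiable instance. Otherwise delete the elements without a
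sort. If nothing is left, output the empty instance. In the remaining
case Theorem~\ref{blowup} gives an equivalent nonempty instance of
$\Theta^Z$, and Lemma~\ref{rare} turns it into an equivalent instance of
$\Theta$.

(2) Let $G$ be an instance on $V$ with $|V|=n\ge r|D|+2$. Run through all
sets $X\subseteq V$ with $|X|\le(r-1)|D|$. Identify $X$ with $[k]$, and
let $Z$ be the instance induced on it. Skip $X$ if $Z\notin\mathcal{Z}$.
Otherwise apply Theorem~\ref{boxes} to $G^Z$. For every box $\lambda$
obtained, form the sorted instance $J$ that has the vertices, the
$\sigma^Z$-structure and all non-unary constraints of $G^Z$, with the
sorts
$$s(v)=\big(G^Z(v),\lambda(v)\big).$$
Put $J$ on the list together with each frame $B$ of $\Theta^Z$. This
takes time $n^{O(\log n)}$.

Every $B$-solution of $J$ is a solution of $G^Z$, whether or not it lies
in $\lambda$. So if $J\in L_B$ for some entry of the list, then $G$ is
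satisfiable.

Conversely, let $\varphi$ be a solution of $G$. Let $X$ be the set of
vertices whose colour is used fewer than $r$ times. The corresponding
solution $\psi$ of $G^Z$ is thick, so it is contained in one of our free
boxes $\lambda$. By freeness there is a frame $B$ such that
$$L_1\times\dots\times L_j\subseteq B\big((U_1,L_1),\dots,(U_j,L_j)\big)$$
whenever all the sorts $(U_i,L_i)$ occur in $J$. Then $\psi$ is a
$B$-solution of $J$.
\end{proof}

\begin{corollary}\label{quasi}
For every template $\Theta$ the problem $\Part(\Theta)$ is NP-complete or
solvable in time $n^{O(\log n)}$.
\end{corollary}

\begin{proof}
If every instance is satisfiable, there is nothing to prove. Otherwise
apply Lemma~\ref{union} to the languages of Theorem~\ref{equiv}. If one
of them is NP-complete, use (1). If all of them are in P, use (2).
\end{proof}

For plain templates the borderline can be described explicitly.

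\begin{definition}
Let $B$ be a frame of a plain template. A {\it model} of $B$ is a family
$P=(P_s)_{s\in S}$ of possibly empty sets $P_s\subseteq U_s$ such that
$$P_{s_1}\times\dots\times P_{s_j}\subseteq B(s_1,\dots,s_j)$$
for all $2\le j\le r$ and all sorts $s_1,\dots,s_j$.

The structure ${\bf T}_P$ has the base set $\{(s,a):a\in P_s\}$. It has
the unary relation $\{s\}\times P_s$ for every sort $s$. For every
$2\le j\le r$, $R\in\Gamma_j$ and $s_1,\dots,s_j\in S$ it has the
relation
$$\big\{\big((s_1,a_1),\dots,(s_j,a_j)\big):
(a_1,\dots,a_j)\in R\cap(P_{s_1}\times\dots\times P_{s_j})\big\}.$$
Let $\T_B$ be the set of the structures ${\bf T}_P$. The frame $B$ is
{\it hard} if some maximal member of $\T_B$ has no Siggers polymorphism.
\end{definition}

For the $M$-partition problem of graphs, a frame prescribes ``edge'' or
``non-edge'' for every pair of sorts. A model is a choice of sets of
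parts such that $M$ has no $0$ on $P_s\times P_t$ in the first case, and
no $1$ in the second.

\begin{theorem}\label{criterion}
Let $\Theta$ be plain. If $\Theta^Z$ has a hard frame for some
$Z\in\mathcal{Z}$, then $\Part(\Theta)$ is NP-complete. Otherwise it is
solvable in time $n^{O(\log n)}$. If $r=2$ and $\Gamma_2$ covers $D^2$,
in particular for matrix partitions of graphs and digraphs, it suffices
to consider the frames of $\Theta$ itself.
\end{theorem}

\begin{proof}
Let $B$ be a frame of $\Theta^Z$. A sorted instance $J$ can be read as a
structure of the type of $\T_B$. It has a $B$-solution iff it maps to
some ${\bf T}_P$: given a $B$-solution $\psi$, let $P_s$ be the set of
colours that $\psi$ uses on the sort $s$. So if no frame is hard, then by
Lemma~\ref{union} each entry of the list in the proof of
Theorem~\ref{equiv} can be decided in polynomial time.

Now let $B$ be hard, as witnessed by the maximal structure ${\bf T}_P$,
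which must be nonempty. The fourth power of ${\bf T}_P$, restricted to
quadruples of a single sort and factored by the Siggers identity, is a
sorted instance. It does not map to ${\bf T}_P$. Otherwise we could
extend the map by a constant to the quadruples of mixed sorts, which lie
in no tuple of the power, and get a Siggers polymorphism. By maximality
its disjoint union with ${\bf T}_P$ has no $B$-solution. So $\Theta$ has
an unsatisfiable instance, by Theorem~\ref{blowup} and Lemma~\ref{rare}.

By Lemma~\ref{union}, $\CSP(\T_B)$ is NP-complete. In an input of this
problem every tuple prescribes the sorts of its elements. Elements that
lie in no tuple can be deleted, and if an element is prescribed two sorts,
then the answer is negative. In the remaining case the input is a sorted
instance. Hence $\CSP(\T_B)$ reduces to $L_B$, and so to $\Part(\Theta)$.

For the last statement, Theorem~\ref{boxes} covers all solutions in this
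case. So only $X=\emptyset$ is needed in the proof of
Theorem~\ref{equiv}, and for the empty $Z$ the template $\Theta^Z$ is
$\Theta$ up to renaming the colours.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{matrix}]
By Section~2 each of these problems is equivalent to $\Part(\Theta)$ for
a plain template that can be computed from the matrix. The condition of
Theorem~\ref{criterion} involves finitely many explicit finite
structures, so it can be checked by exhaustive search.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{logic}]
We split the conjunctions at cut vertices, as in \cite{FV}. Suppose that
a conjunction $C$ contains a literal $\ell$ with a symbol from $\tau$,
and that its incidence graph has a node other than $\ell$ and the
variables of $\ell$. Delete $\ell$ from the graph, and let $K$ be the
component of such a node. Since $\ell$ lies on no cycle, $K$ contains at
most one variable of $\ell$. Write $C=C_1\wedge C_2$, where $C_1$ is the
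part of $C$ on $K$. Introduce a new existentially quantified unary
predicate $Q$.

If $C_1$ and $C_2$ share a variable $x$, replace $C$ by the two
conjunctions $C_1\wedge Q(x)$ and $C_2\wedge\neg Q(x)$. A suitable $Q$
exists iff no element is the value of $x$ both in a realization of $C_1$
and in a realization of $C_2$, that is, iff $C$ is not realized.

If they share no variable, choose a variable $y$ of $C_1$ and a variable
$z$ of $C_2$. Replace $C$ by $C_1\wedge Q(y)$, $C_2\wedge\neg Q(z)$ and
$Q(y)\wedge\neg Q(z)$. The last conjunction forces $Q$ to be constant, so
a suitable $Q$ exists iff one of $C_1$ and $C_2$ is not realized.

The incidence graphs of $C_1$ and $C_2$ are proper subgraphs of that of
$C$, so this process ends. Then every conjunction with a $\tau$-literal
consists of this literal and of conditions on the quantified predicates
at its variables. Let $D$ be the set of all combinations of values of the
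quantified predicates, and let $\sigma$ consist of the input symbols
outside $\tau$. The conjunctions without a $\tau$-literal define a finite
set $\F$ of $\sigma$-patterns. The others restrict the colouring of each
set of vertices according to the $\tau$-tuples assigned to it, and they
define sets $\Gamma_j$ as in Section~2. As there, the problem is
equivalent to $\Part(\Theta)$, and Corollary~\ref{quasi} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
Let $r\ge2$ bound the arities and the sizes of the forbidden
substructures. We may assume that $\mathcal{C}$ has members of every
size, since otherwise it is finite up to isomorphism. Let $D$ be the base
set of ${\bf T}$; we may assume that it is nonempty. For
${\bf A}\in\mathcal{C}$ on $[j]$, the homomorphisms
${\bf A}\to{\bf T}$ form a subset of $D^j$. Let $\Gamma_j$ consist of
these subsets. This defines a plain template $\Theta$.

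A member of $\mathcal{C}$ gives an instance of $\Theta$ through its
induced substructures on at most $r$ elements, and the solutions are its
homomorphisms to ${\bf T}$.

Conversely, given an instance of $\Theta$, choose on every nonempty set
$e$ of at most $r$ vertices a structure ${\bf A}_e\in\mathcal{C}$ that
defines the constraint on $e$. Let ${\bf A}$ be the union of these
structures. Its homomorphisms to ${\bf T}$ are the solutions of the
instance. The substructure that ${\bf A}$ induces on $e$ arises from
${\bf A}_e$ by adding tuples, so it is in $\mathcal{C}$. Hence ${\bf A}$
has no forbidden substructure, and ${\bf A}\in\mathcal{C}$. The theorem
follows from Corollary~\ref{quasi}.
\end{proof}

\end{document}
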